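\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\U}{\mathbb U}
\newcommand{\CC}{\mathscr C}
\newcommand{\G}{\mathcal G}
\newcommand{\Z}{Z^{(N)}}
\newcommand{\nH}[2]{\|#1\|_{H^{#2}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{\textsc{Bernstein--von Mises theorems for data assimilation\\ from local and delayed observations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A solution of a reaction-diffusion system, or of the two-dimensional Navier--Stokes equations, is observed with noise at $N$ points drawn from an arbitrary open subset of space-time that begins at a positive time. Its initial condition has a Gaussian process prior. The inverse problem is severely ill-posed, and the posterior for the initial condition contracts only logarithmically. We prove that the posterior for the state on the whole domain, at times after the observations begin, is nevertheless asymptotically Gaussian at scale $1/\sqrt N$, in Wasserstein distance for the supremum norm. Its mean is an efficient estimator, and the limiting variance is the minimal energy of a null control for the adjoint equation. For Navier--Stokes we require that the prior is placed shortly before the first observation. The proof constructs a non-linear change of variables that linearises the flow beyond the noise level and almost preserves the prior. We also show that the forecast started from the posterior mean of the initial condition, which is efficient under complete observations, can now converge only logarithmically.
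\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Bayesian inference from incomplete observations of a dynamical system}

Let $\Omega=\R^d/\mathbb Z^d$, and let $u_\theta:[0,T]\times\Omega\to\R^m$ solve a non-linear parabolic equation with unknown initial condition $\theta$. The data $\Z=(Y_i,X_i)_{i=1}^N$ are
\begin{equation}\label{data}
Y_i=u_\theta(X_i)+\varepsilon_i,\qquad X_i\sim\lambda,\quad\varepsilon_i\sim\mathcal N(0,I_m).
\end{equation}
All the $X_i,\varepsilon_i$ are independent, and the probability measure $\lambda$ on $[0,T]\times\Omega$ describes when and where measurements are made. A Gaussian prior $\Pi$ for $\theta$ gives the posterior
\begin{equation}\label{post}
d\Pi(\theta|\Z)\propto\exp\Big\{-\frac12\sum_{i=1}^N|Y_i-u_\theta(X_i)|^2\Big\}d\Pi(\theta).
\end{equation}
Its images under $\theta\mapsto u_\theta(t)$ are the smoothing, filtering and forecast distributions of data assimilation \cite{CDRS09,LSZ15}. Many algorithms treat these as Gaussian. One wants to know whether this is correct for large $N$, and whether the resulting error bars are valid when the data come from a fixed $\theta_0$.

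Nickl \cite{N24} answered both questions positively for scalar reaction-diffusion equations, by a Bernstein--von Mises (BvM) theorem. Konen and Nickl \cite{KN25} did so for the $2D$ Navier--Stokes equations, and Konen \cite{K26} proved matching information lower bounds. In both BvM theorems $\lambda$ is uniform on the \emph{entire} cylinder $[0,T]\times\Omega$. Measurements everywhere in space and arbitrarily close to $t=0$ give a polynomial rate for $\theta$, and an information operator that is invertible between Sobolev spaces. The proofs depend on both facts.

In practice sensors cover part of the domain and report after the initial time. Both facts then fail. Even with full spatial coverage, Nickl and Titi \cite{NT24} showed that any delay makes the minimax rate for $\theta$ logarithmic. The error $\|\theta-\theta_0\|^2$ made by linearising $\theta\mapsto u_\theta$ is then far larger than $1/\sqrt N$, so the usual quadratic expansion of the likelihood is unavailable.

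For severely ill-posed problems, Gaussian asymptotics are known when the model is linear in the infinite-dimensional parameter \cite{KVV13,GK20,MV26}, or when the parameter is finite-dimensional \cite{B22}. Partially observed ordinary differential equations are treated in \cite{PJCB}. On the deterministic side, Puel \cite{P09} observed that null controllability allows stable recovery of the \emph{later} state of a linear parabolic equation from local measurements. We show that the posterior (\ref{post}) exploits this stability optimally in the non-linear problem. We know of no earlier BvM theorem for a severely ill-posed model that is non-linear in its infinite-dimensional parameter.

\subsection{Asymptotics for posterior measures in reaction-diffusion and Navier--Stokes equations}

Fix $\nu>0$. We consider the equations
\begin{align}
\partial_tu&=\nu\Delta u+f(u),\tag{RD}\\
\partial_tu&=\nu\Delta u-\mathsf P(u\cdot\nabla u)+f,\tag{NS}
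\end{align}
with $u(0)=\theta$. In (RD), $d$ and $m$ are arbitrary, and $f\in C^\infty(\R^m,\R^m)$ satisfies $y\cdot f(y)\le C(1+|y|^2)$. This includes the compactly supported reactions of \cite{N24} and the Allen--Cahn equation. In (NS), $d=m=2$, all function spaces consist of divergence free fields with mean zero, $\mathsf P$ is the orthogonal projector onto such fields, and $f$ is a smooth time-independent forcing.

\begin{condition}\label{design}
For some $\tau\in(0,T)$, the measure $\lambda$ is carried by $[\tau,T]\times\Omega$, and one of the following holds.

a) For every $t>\tau$, $\lambda$ dominates a positive multiple of Lebesgue measure on some non-empty open subset of $(\tau,t)\times\Omega$.

b) $\lambda$ dominates a positive multiple of $\delta_\tau\otimes dx$.
\end{condition}

Case a) covers the uniform law on \emph{any} non-empty open set at positive distance from $\{t=0\}$, for instance a short time window times a small ball. Case b) covers observations of the field at one or several fixed times.

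Throughout, $L=\log N$, and the prior is
\begin{equation}\label{prior}
\Pi=\mathcal N\big(0,\rho^{-2}(1-\Delta)^{-\gamma}\big),\qquad\rho^2=L^{1+d/2}.
\end{equation}
This is the rescaling device of \cite{MNP21}, with a logarithmic factor in place of a polynomial one. Write $u_0=u_{\theta_0}$. For (NS), and only there, we assume
\begin{equation}\label{gap}
\int_0^\tau\|\nabla u_0(t)\|_{L^\infty}\,dt\le\frac1{25}.
\end{equation}
This puts no restriction on the viscosity, on the sensors, or on the length of the observation and forecast windows. For any flow that is smooth on some interval before the first observation, it holds once the origin of time, where the prior is placed, is taken close enough to that observation.

Let $\I h$ be the solution, with initial value $h$, of the equation linearised at $u_0$. Fix $t_{\min}\in(\tau,T)$; the horizon $T$ may lie beyond the last observation. Equip $\CC=C([t_{\min},T]\times\Omega,\R^m)$ with the supremum norm, and let $\mathscr W_1$ be the $1$-Wasserstein distance between laws on $\CC$.

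\begin{theorem}\label{main}
Consider (RD), or (NS) under (\ref{gap}). Let $\theta_0$ be smooth, let $\gamma>2+3d$, and assume Condition \ref{design}. There is a centred Gaussian random element $\U$ of $\CC$ such that
\begin{equation}\label{var}
E\,F(\U)^2=\sup_{0\ne h\in H^\gamma}\frac{F(\I h)^2}{\|\I h\|_{L^2(\lambda)}^2}\qquad\text{for all }F\in\CC^*.
\end{equation}
Let $\bar u_N=E^\Pi[u_\theta|\Z]$. If the data are generated by $\theta_0$, then as $N\to\infty$
\begin{equation}\label{bvm}
\mathscr W_1\Big(\mathrm{Law}\big(\sqrt N(u_\theta-\bar u_N)\,\big|\,\Z\big),\mathrm{Law}(\U)\Big)\to^P0
\quad\text{and}\quad\sqrt N(\bar u_N-u_0)\to^d\U\ \text{ in }\CC.
\end{equation}
\end{theorem}

The right side of (\ref{var}) is the Cram\'er--Rao bound for estimating $F(u_\theta)$. It equals $\|v_F\|^2_{L^2(\lambda)}$, where $v_F$ is the solution of least norm of
$$\langle v,\I h\rangle_{L^2(\lambda)}=F(\I h)\quad\text{for all }h.$$
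For $F(u)=\langle u(t),\psi\rangle_{L^2}$, this equation says that the solution of the backward adjoint equation with source $\psi\delta_t-v\lambda$ vanishes at time zero. So $v_F$ is the null control of minimal energy acting on the sensor region. The proof gives
$$\sqrt NF(\bar u_N-u_0)=N^{-1/2}\sum_i\varepsilon_i\cdot v_F(X_i)+o_P(1),$$
so $\bar u_N$ is asymptotically efficient \cite[Lemma 25.23]{V98}. By the argument of \cite{CN13,KN25}, (\ref{bvm}) also implies that sup-norm credible bands about $\bar u_N$ have width of order $1/\sqrt N$ and asymptotically exact coverage. These bands include the unobserved part of $\Omega$.

The theorems of \cite{N24,KN25} are centred at $u_{\tilde\theta_N}$, where $\tilde\theta_N=E^\Pi[\theta|\Z]$. With a delay that centring can be badly wrong: the non-linearity remains visible in the posterior for $\theta$.

\begin{theorem}\label{neg}
Under the hypotheses of Theorem \ref{main} there is $C<\infty$ with the following properties.

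i) $\sup_{\vartheta\in L^2}\Pi(\|\theta-\vartheta\|_{L^2}\le L^{-C}\,|\,\Z)\to^P0$.

ii) For (RD) with $m=1$ and $f''(u_0)>0$ on $[0,T]\times\Omega$, with probability tending to one,
$$u_0-u_{\tilde\theta_N}\ge L^{-C}\quad\text{everywhere on }[\tau,T]\times\Omega.$$
\end{theorem}

In the setting of ii), averaging posterior forecasts is optimal, while forecasting from the posterior average attains no polynomial rate.

The main step in the proofs is the construction of a map $\Psi=\mathrm{Id}+K$, where $K$ is small and has finite-dimensional range, such that
$$u_\theta-u_0=\I\big(\Psi(\theta)-\theta_0\big)+o(1/\sqrt N)$$
wherever the posterior has its mass. The term $K(\theta)$ is a correction of the initial condition whose linear evolution reproduces the non-linear interactions that occur before time $\tau$. It is so small that $\Psi$ asymptotically preserves the prior. Hence the posterior of $\Psi(\theta)$ is asymptotically Gaussian, even in total variation.

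Related ideas are the normal form of Foias and Saut \cite{FS87}, which linearises decaying flows as $t\to\infty$, and the range invariance condition of regularisation theory \cite{Ka24}. In \cite{KSV24} the prior is placed directly on a linearising parameter. Here $\Psi$ depends on $\theta_0$ and $N$, and is used only in the proof.

We do not know whether (\ref{gap}) can be removed. We also do not treat local sensors that start at exactly $t=0$, except by discarding the data from an initial interval.

\subsection{Notation and preliminaries}

We write $\nH hs=\|(1-\Delta)^{s/2}h\|_{L^2}$, and $\|\cdot\|$ for the norm of $L^2(\Omega)$ and for the operator norm on it. For a function $g$ of time and space, $\|g\|_\infty$ is the supremum norm over $[\tau,T]\times\Omega$, $\|g\|_\lambda$ is the norm of $L^2(\lambda)$, and $\|g\|_N^2=N^{-1}\sum_i|g(X_i)|^2$. The constants implied by $\lesssim$ never depend on $N$, which is always taken sufficiently large. Statements about the data refer to their law under $\theta_0$. Put
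$$\delta=L^d/\sqrt N.$$
Note that $\rho=o(L^d)$, and that $e^{-\rho^2}$ decays faster than any power of $N$. Standard facts about Gaussian measures are in \cite[Ch.~2]{GN16}.

\section{Functional Bernstein--von Mises theorems}

\subsection{A general result for severely ill-posed problems}

\begin{condition}\label{gen}
Let $\theta_0\in H^{2\gamma}$ and $1+d/2<\beta<\gamma-d/2$. Let $\theta\mapsto u_\theta$ be continuous from $H^\beta$ to $C([\tau,T]\times\Omega)$, and put $w_\theta=u_\theta-u_0$. Let $\I:L^2\to C([\tau,T]\times\Omega)$ be bounded and linear. Assume the following for every $M\ge2$ and all large $N$.

\smallskip
A) [Growth] $\|w_\theta\|_\infty\lesssim1+\nH\theta\beta$ for all $\theta\in H^\beta$.

\smallskip
B) [Entropy] The sets $\{w_\theta:\nH{\theta-\theta_0}\beta\le M\}$ and $\{\I h:\nH h\beta\le M\}$ can be covered by $e^{C_M\rho^2}$ balls of $\|\cdot\|_\infty$-radius $N^{-3}$.

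\smallskip
C) [Observability] $\|\I h\|_{H^{2d+2}((t_{\min},T)\times\Omega)}\lesssim\|\I h\|_\lambda$ for all $h\in H^\gamma$.

\smallskip
D) [Logarithmic stability] $\|h\|\lesssim L^{-\beta/2}\nH h\beta+N^{1/3}\|\I h\|_\lambda$ for all $h\in H^\gamma$.

\smallskip
E) [Normal form] There are a subspace $E\subset H^\gamma$ with $\dim E\lesssim L^{d/2}$ and a map $K:H^1\to E$ such that
$$\sup_\theta\nH{K(\theta)}\gamma=o(\rho^{-2}),\qquad\sup_{\theta\ne\theta'}\frac{\nH{K(\theta)-K(\theta')}1}{\nH{\theta-\theta'}1}=o(L^{-d/2}).$$
Moreover $\Psi=\mathrm{Id}+K$ has the following property. If $\nH{\theta-\theta_0}\beta\le M$, and at least one of $\|w_\theta\|_\lambda$ and $\|\I(\Psi\theta-\theta_0)\|_\lambda$ is at most $2\delta$, then
$$\|w_\theta\|_\infty\lesssim N^{-0.49},\qquad\|w_\theta-\I(\Psi\theta-\theta_0)\|_\infty\lesssim N^{-0.52}.$$
\end{condition}

Since $K$ is a contraction, $\Psi$ is a homeomorphism of $H^1$. The log-likelihood ratio and its linearised version are
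\begin{align*}
\ell(\theta)&=\sum_i\varepsilon_i\cdot w_\theta(X_i)-\frac N2\|w_\theta\|_N^2,\\
\ell'(\theta)&=\sum_i\varepsilon_i\cdot\I(\theta-\theta_0)(X_i)-\frac N2\|\I(\theta-\theta_0)\|_\lambda^2.
\end{align*}
The posterior is proportional to $e^\ell d\Pi$. Let $\Gamma_N$ be the \emph{Gaussian} probability measure proportional to $e^{\ell'}d\Pi$.

\begin{theorem}\label{general}
Assume Condition \ref{gen}, and let $\Psi$ correspond to a sufficiently large fixed $M$. Then
$$\big\|\mathrm{Law}(\Psi\theta\,|\,\Z)-\Gamma_N\big\|_{TV}\to^P0.$$
Moreover there is a centred Gaussian $\U$ in $\CC$ for which (\ref{var}) and (\ref{bvm}) hold.
\end{theorem}

\subsection{Proof of Theorem \ref{general}}

\subsubsection{Change of variables in the prior}

Let $\xi$ be the $H^\gamma$-orthogonal projection onto $E$. It extends to a measurable linear map on a Borel subspace of $H^\beta$ that contains $H^\gamma$ and has full prior measure, and we work on that subspace. Under $\Pi$, the vector $\rho\xi\theta$ is standard normal in $(E,\nH\cdot\gamma)$ and independent of $\theta-\xi\theta$.

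Put $\tn h=\max(\nH h\beta,\nH{\xi h}\gamma)$. Since $\dim E=o(\rho^2)$, Gaussian concentration gives
\begin{equation}\label{tail}
\Pi(\tn\theta\le1/2)\ge1/2,\qquad\Pi(\tn{\theta-\theta_0}>M-1)\le e^{-cM^2\rho^2}
\end{equation}
for $M\ge2+2\nH{\theta_0}\gamma$, with $c>0$ independent of $M$. Define
\begin{align*}
\Theta&=\{\tn{\theta-\theta_0}\le M,\ \|w_\theta\|_\lambda\le2\delta\},\\
\Theta'&=\{\tn{\theta-\theta_0}\le M-1,\ \|\I(\theta-\theta_0)\|_\lambda\le\delta\}.
\end{align*}
If $\Psi\theta\in\Theta'$, then $\tn{\theta-\theta_0}\le M$, and E) gives $\|w_\theta\|_\lambda\le\delta+O(N^{-0.52})$. Hence $\Theta'\subset\Psi(\Theta)$.

The map $\Psi$ leaves $\theta^\perp=\theta-\xi\theta$ unchanged. On the fibre over $\theta^\perp$ it acts by the bi-Lipschitz bijection $x\mapsto x+K(x+\theta^\perp)$ of $E$. Almost everywhere, its Jacobian determinant is $(1+o(L^{-d/2}))^{\dim E}=1+o(1)$. On $\Theta$ the norm $\nH x\gamma$ is bounded, so the density $\exp(-\rho^2\nH x\gamma^2/2)$ also changes by a factor $1+o(1)$. Changing variables on each fibre, a finite-dimensional case of Ramer's formula \cite{R74}, we get
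\begin{equation}\label{cov}
\int_\Theta G\circ\Psi\,d\Pi=(1+o(1))\int_{\Psi(\Theta)}G\,d\Pi\qquad\text{uniformly in measurable }G\ge0.
\end{equation}

\subsubsection{Expansion of the likelihood}

\begin{lemma}\label{emp}
Put $R(g)=\rho\sqrt N\|g\|_\lambda+\rho^2\|g\|_\infty$. With probability tending to one, all $g=w_\theta-\I h$ with $\nH{\theta-\theta_0}\beta\le M$ and $\nH h\beta\le M+1$ satisfy
$$\Big|\sum_i\varepsilon_i\cdot g(X_i)\Big|\lesssim R(g)+\frac1N,\qquad N\big|\|g\|_N^2-\|g\|_\lambda^2\big|\lesssim\|g\|_\infty R(g)+\frac1N,$$
with constants depending on $M$.
\end{lemma}
\begin{proof}
By A) and B), this class is uniformly bounded and has a $4N^{-3}$-net with $e^{C\rho^2}$ elements. Apply Bernstein's inequality to $\varepsilon_i\cdot g(X_i)$ and to $|g(X_i)|^2$, with exceptional probability $e^{-2C\rho^2}$. A union bound gives both estimates on the net. With probability tending to one $\sum_i|\varepsilon_i|\lesssim N$, and then passing from the net to the whole class changes each side by $O(1/N)$.
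\end{proof}

Let $\theta\in\Theta$ and $h=\Psi\theta-\theta_0$. By E),
\begin{gather*}
R(w_\theta-\I h)\lesssim\rho N^{-0.02},\qquad\|w_\theta\|_\infty R(w_\theta)\lesssim\rho L^dN^{-0.49},\\
N\big|\|w_\theta\|^2_\lambda-\|\I h\|_\lambda^2\big|\lesssim L^dN^{-0.02}.
\end{gather*}
The lemma therefore gives $\sup_\Theta|\ell-\ell'\circ\Psi|\to^P0$. Together with (\ref{cov}),
\begin{equation}\label{cov2}
\int_\Theta(G\circ\Psi)\,e^\ell d\Pi=(1+o_P(1))\int_{\Psi(\Theta)}G\,e^{\ell'}d\Pi\qquad\text{uniformly in }G\ge0.
\end{equation}

\subsubsection{Posterior contraction and localisation}

The inequalities in this step hold with probability tending to one. The constants $C_1,C_2,C_3$ do not depend on $M$.

We first bound the normalising constants from below, using the link between entropy and small balls of \cite{KL93}. By (\ref{tail}) and B) with radius $2$, the set $\{\tn h\le1/2\}$ has a Borel subset of prior mass at least $e^{-C\rho^2}$ on which $\I h$ varies by at most $2N^{-3}$. If $h,h'$ are independent draws from $\Pi$, then $(h-h')/\sqrt2$ has law $\Pi$. So the symmetric set
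$$B_0=\{\tn h\le1,\ \|\I h\|_\infty\le N^{-2}\}$$
has mass at least $e^{-2C\rho^2}$. The Cameron--Martin theorem gives $\Pi(\theta_0+B_0)\ge\exp(-\rho^2\nH{\theta_0}\gamma^2/2)\Pi(B_0)$. On $\theta_0+B_0\subset\Theta'$ we have $\ell'=o_P(1)$ uniformly. Using (\ref{cov2}) with $G=1$, we conclude that
\begin{equation}\label{evid}
\int_{\Theta'}e^{\ell'}d\Pi\ge e^{-C_1\rho^2},\qquad\int_\Theta e^\ell d\Pi\ge e^{-C_1\rho^2}.
\end{equation}

For the upper bounds let $G_0(\theta)=1+\nH{\theta-\theta_0}\beta$. Since $E_{\theta_0}e^{\ell(\theta)}=1$, the inequalities of Markov and Cauchy--Schwarz and (\ref{tail}) give
$$\int_{\tn{\theta-\theta_0}>M}G_0\,e^\ell d\Pi\le e^{\rho^2-cM^2\rho^2/2}.$$
If $\tn{\theta-\theta_0}\le M$ and $x=\sqrt N\|w_\theta\|_\lambda$, then Lemma \ref{emp} gives
\begin{equation}\label{upper}
\ell(\theta)\le-x^2/2+C_M(\rho x+\rho^2).
\end{equation}
Outside $\Theta$ we have $x>2L^d$, and the right side is at most $-L^{2d}$.

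For the linear model use Lemma \ref{emp} with radius $2$, and homogeneity. For every $h\in H^\beta$, with $x=\sqrt N\|\I h\|_\lambda$,
$$\ell'(\theta_0+h)\le-x^2/2+C_2(\rho x+\rho^2\nH h\beta)\le-x^2/4+C_2^2\rho^2+C_2\rho^2\nH h\beta.$$
The prior law of $\rho\theta$ does not depend on $N$. So the Cauchy--Schwarz inequality and Fernique's theorem yield
$$\int_{(\Theta')^c}G_0\,e^{\ell'}d\Pi\le e^{C_3\rho^2}\big(e^{-cM^2\rho^2}+e^{-L^{2d}/2}\big)^{1/2}.$$
Now fix $M$ large enough. Dividing these bounds by (\ref{evid}) gives
\begin{equation}\label{loc}
\int_{\Theta^c}G_0\,d\Pi(\cdot|\Z)+\int_{\Psi(\Theta)^c}G_0\,d\Gamma_N\le e^{-\rho^2}.
\end{equation}
By (\ref{cov2}) and (\ref{loc}) the ratio of the two normalising constants tends to one. Hence
\begin{equation}\label{cov3}
\int_\Theta G\circ\Psi\,d\Pi(\cdot|\Z)=(1+o_P(1))\int_{\Psi(\Theta)}G\,d\Gamma_N\qquad\text{uniformly in }G\ge0.
\end{equation}
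The last two displays prove the total variation statement.

\subsubsection{The linear model and the limiting process}

The operator $\I:H^\gamma\to L^2(\lambda)$ is compact. It is injective, as one sees by letting $N\to\infty$ in D). So there are an orthonormal basis $(\phi_j)$ of $H^\gamma$ and numbers $s_j>0$ such that the functions $\psi_j=\I\phi_j/s_j$ are orthonormal in $L^2(\lambda)$.

Let $\mathcal K=H^{d+1}((t_{\min},T)\times\Omega)\subset\CC$. By C), the map $(c_j)\mapsto\sum c_j\psi_j$ is bounded from $\ell^2$ to $H^{2d+2}((t_{\min},T)\times\Omega)$, whose embedding into $\mathcal K$ is Hilbert--Schmidt. Therefore $\sum_j\|\psi_j\|_{\mathcal K}^2<\infty$. With $g_j$ independent standard normal variables, define
$$\U=\sum_jg_j\psi_j,\qquad W_j=N^{-1/2}\sum_i\varepsilon_i\cdot\psi_j(X_i),\qquad\Delta_N=\sum_jW_j\psi_j.$$
Then $EF(\U)^2=\sum_jF(\psi_j)^2$, which is (\ref{var}), and $v_F=\sum_jF(\psi_j)\psi_j$. The $W_j$ are centred and uncorrelated with unit variance. Thus $\Delta_N$ is a normalised sum of i.i.d.\ square integrable elements of $\mathcal K$ with the covariance of $\U$. The central limit theorem in Hilbert space gives $\Delta_N\to^d\U$.

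Under $\Pi$ the coordinates of $\theta$ in the basis $(\phi_j)$ are independent $\mathcal N(0,\rho^{-2})$, and $\ell'$ is diagonal in these coordinates. Put $\theta_{0,j}=\langle\theta_0,\phi_j\rangle_{H^\gamma}$ and $p_j=Ns_j^2/(\rho^2+Ns_j^2)$. Completing squares shows that, under $\Gamma_N$, the process $\sqrt N\I(\theta-\theta_0)$ has the law of
\begin{equation}\label{three}
\sum_j\sqrt{p_j}\,g_j\psi_j+\sum_jp_jW_j\psi_j-\rho\sum_j\sqrt{p_j(1-p_j)}\,\theta_{0,j}\psi_j.
\end{equation}
Each $p_j$ tends to one. By dominated convergence, the first two sums differ from $\U$ and $\Delta_N$ by terms that tend to zero in mean square in $\mathcal K$.

The last term in (\ref{three}) has squared norm $\lesssim\rho^2\Sigma$, where $\Sigma=\sum_j(1-p_j)\theta_{0,j}^2$. The element $h=\sum_j(1-p_j)\theta_{0,j}\phi_j$ satisfies
$$\Sigma=\langle\theta_0,h\rangle_{H^\gamma}=\nH h\gamma^2+N\rho^{-2}\|\I h\|_\lambda^2.$$
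By D) it follows that
$$\Sigma\le\nH{\theta_0}{2\gamma}\|h\|\lesssim(L^{-\beta/2}+\rho N^{-1/6})\Sigma^{1/2}.$$
Hence $\rho^2\Sigma\lesssim L^{1+d/2-\beta}\to0$. Writing $\Xi(\theta)=\sqrt N\I(\theta-\theta_0)-\Delta_N$, we have proved
\begin{equation}\label{lin}
\mathscr W_1\big(\Gamma_N\circ\Xi^{-1},\mathrm{Law}(\U)\big)\to^P0.
\end{equation}

\subsubsection{Convergence in function space}

Let $F:\CC\to\R$ be $1$-Lipschitz with $F(0)=0$. Uniformly in such $F$,
\begin{align*}
\int F(\sqrt Nw_\theta-\Delta_N)\,d\Pi(\theta|\Z)&=\int_\Theta F(\Xi(\Psi\theta))\,d\Pi(\theta|\Z)+o_P(1)\\
&=\int F(\Xi)\,d\Gamma_N+o_P(1).
\end{align*}
The first equality uses E) on $\Theta$, and A) with (\ref{loc}) outside it. The second uses (\ref{cov3}) for the positive and negative parts of $F(\Xi)$, the bound $\int\|\Xi\|_\CC\,d\Gamma_N=O_P(1)$ from (\ref{lin}), and (\ref{loc}) again.

By (\ref{lin}), the posterior law of $\sqrt Nw_\theta-\Delta_N$ therefore converges to that of $\U$ in $\mathscr W_1$, in probability. Testing with linear functionals of norm one gives $\|\sqrt N(\bar u_N-u_0)-\Delta_N\|_\CC\to^P0$. Both limits in (\ref{bvm}) follow. \qed

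\subsection{Proofs of Theorems \ref{main} and \ref{neg}}

Theorem \ref{main} follows from Theorem \ref{general} once Condition \ref{gen} is verified. Parts A) and B) are proved in Section \ref{sreg}, parts C) and D) in Section \ref{sobs}, and part E) in Section \ref{snf}.

\begin{proof}[Proof of Theorem \ref{neg}]
We work on events of probability tending to one.

i) By (\ref{evid}) and (\ref{upper}), the restriction of the posterior to $\Theta$ is at most $e^{C\rho^2}\Pi$. Expand $\theta$ in a real eigenbasis of $\Delta$, and let $n=\lceil\rho^2\rceil$. Under $\Pi$ the first $n$ coefficients are independent normal variables with standard deviations at least $L^{-C'}$, for some $C'$. So every $L^2$-ball of radius $\epsilon=L^{-C'-1}$ has prior mass at most $L^{-n}=o(e^{-C\rho^2})$. Now use (\ref{loc}).

ii) Let $E_*$ be expectation under the posterior conditioned on $\Theta$, and let $\theta_*=E_*\theta$. By (\ref{loc}) and (\ref{smooth}) below, $\|u_{\tilde\theta_N}-u_{\theta_*}\|_\infty\le1/N$. By E), $\|E_*u_\theta-u_0\|_\infty\lesssim N^{-0.49}$. It therefore suffices to bound $y=E_*u_\theta-u_{\theta_*}$ from below. This function solves
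$$\partial_ty-\nu\Delta y=Vy+g,\qquad y(0)=0,\qquad g=E_*f(u_\theta)-f(E_*u_\theta),$$
with $V$ bounded.

By (\ref{decay}) and (\ref{smooth}) below, $w_\theta\to0$ uniformly on $[0,T]\times\Omega$ and in $\theta\in\Theta$. As $f''$ is bounded below by a positive constant near the range of $u_0$, we get $g\gtrsim E_*|u_\theta-u_{\theta'}|^2$, where $\theta'$ is an independent copy of $\theta$. The heat kernel is bounded below at times $\ge\tau/2$. The comparison principle thus gives, on $[\tau,T]\times\Omega$,
$$y\gtrsim\int_0^{\tau/2}E_*\|u_\theta(s)-u_{\theta'}(s)\|^2ds.$$
By i), $\|\theta-\theta'\|\ge\epsilon$ with probability at least $1/2$, while $\nH{\theta-\theta'}1\lesssim1$. In that case the lower bound in Lemma \ref{lc}\,i) gives $\|u_\theta(s)-u_{\theta'}(s)\|\gtrsim\epsilon$ for $s\le\epsilon^2$. Hence $y\gtrsim\epsilon^4$.
\end{proof}

\section{PDE results}

Since $\gamma>2+3d$, we can fix real numbers $k,\beta$ with
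\begin{equation}\label{kb}
k>1+d/2,\qquad\beta<\gamma-d/2,\qquad\beta-k>(\gamma+d)/2.
\end{equation}
Put $A=-\nu\Delta$ and write either equation as $u'+Au=\mathscr N(u)$. For (RD) set $\mathsf P=\mathrm{Id}$.

\subsection{Regularity estimates and entropy}\label{sreg}

Both equations have unique solutions in $C([0,T],H^\beta)$ for $\theta\in H^\beta$, and $u_0$ is smooth on $[0,T]\times\Omega$; see \cite[Chs.~13, 15, 17]{Tay}. We recall the bounds we need. The maximum principle, applied to $|u|^2$ for (RD) and to $\operatorname{curl}u$ for (NS), gives
$$\sup_{t\le T}\|u_\theta(t)\|_{L^\infty}\lesssim1+\|\theta\|_{C^1}.$$
This proves Condition \ref{gen}A). Moser's inequality $\nH{\mathscr N(u)}{\beta-1}\le C(\|u\|_{L^\infty})(1+\nH u\beta)$, Duhamel's formula and the singular Gronwall inequality then bound $\nH{u_\theta(t)}\beta$ uniformly on bounded sets of $H^\beta$. From now on all initial conditions satisfy $\nH{\theta-\theta_0}\beta\le M+1$, and constants may depend on $M$.

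We call $z$ a \emph{perturbation} if it solves a linear equation
\begin{equation}\label{pert}
z'+Az=\mathsf P(-a\cdot\nabla z+Vz),\qquad\operatorname{div}a=0,\quad\nH{a(t)}\beta+\nH{V(t)}{\beta-1}\lesssim1,
\end{equation}
with $V$ matrix valued. There are three examples.
\begin{itemize}
\item The difference $z=u_\theta-u_{\theta'}$. For (RD), $a=0$ and $V=\int_0^1Df(u_{\theta'}+sz)ds$. For (NS), $a=u_{\theta'}$ and $Vz=-z\cdot\nabla u_\theta$.
\item A solution of the linearised equation, whose coefficients are obtained by setting $\theta=\theta'=\theta_0$. We denote its evolution operator by $U(t,s)$, so that $\I h=U(\cdot,0)h$.
\item The time reversal of an adjoint solution $s\mapsto U(t,s)^*y$. Here $a$ changes sign and $V$ is transposed.
\end{itemize}

The right side of (\ref{pert}) maps $H^j$ boundedly to $H^{j-1}$ for $0\le j\le\beta$. Duhamel's formula and the singular Gronwall inequality give
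\begin{equation}\label{smooth}
\nH{z(t)}{j'}\lesssim(t-s)^{-(j'-j)/2}\nH{z(s)}j,\qquad s<t,\quad0\le j\le j'\le\beta.
\end{equation}
One proves this first for $j'\le j+1/2$, and then subdivides $[s,t]$. For $U$ and $U^*$ the coefficients are smooth, and there is no upper limit on $j'$.

To prove Condition \ref{gen}B) we use a squeezing argument from the theory of attractors \cite{T97}, with short time steps. Let $n=\lceil10L\rceil$ and $s=\tau/(2n)$. By Duhamel's formula,
$$\|z(t+s)-e^{-sA}z(t)\|\lesssim\sqrt s\,\|z(t)\|.$$
The eigenspaces of $A$ with eigenvalue at most $3/s$ have total dimension $\lesssim L^{d/2}$. The component of $z(t+s)$ in these spaces has norm at most $2\|z(t)\|$, and the remaining component has norm at most $\|z(t)\|/4$.

Thus, in time $s$, a set of states of $L^2$-diameter $D$ evolves into a union of $\exp(CL^{d/2})$ sets of diameter at most $D/2$. After $n$ steps, at time $\tau/2$, we have $\exp(CnL^{d/2})\le e^{C'\rho^2}$ sets of diameter at most $N^{-4}$. Now (\ref{smooth}) gives B), for both the non-linear and the linearised flow.

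\subsection{Logarithmic convexity}

The next lemma uses the Dirichlet quotient of Bardos and Tartar \cite{BT73}, as does \cite{NT24}. We need explicit exponents and a version with a source.

\begin{lemma}\label{lc}
Let $0<t\le T$, let $q\ge\exp(2\int_0^t\|\nabla a\|_{L^\infty})$ be fixed, and put $\alpha(r)=r/(r+q(1-r))$ for $r\in[0,1]$.

i) Every perturbation satisfies $\|z(rt)\|\lesssim\|z(0)\|^{1-\alpha(r)}\|z(t)\|^{\alpha(r)}$. If $0\ne z(0)\in H^1$, then also
$$\|z(t)\|\gtrsim\exp\big(-qt\langle Az(0),z(0)\rangle/\|z(0)\|^2\big)\|z(0)\|.$$

ii) Let $z$ solve (\ref{pert}) with an additional source $g$. Suppose that, for some $B>0$ and $b\ge0$,
$$\|z(0)\|\lesssim B,\qquad\|z(t)\|\lesssim BN^{-b},\qquad\|g(rt)\|\lesssim BN^{-br}\quad(0\le r\le1).$$
Then $\|z(rt)\|\lesssim BN^{-br/q}$.
\end{lemma}
\begin{proof}
i) By approximation we may assume $0\ne z(0)\in H^1$. As long as $z\ne0$, put $\Lambda=\langle Az,z\rangle/\|z\|^2$. Integration by parts gives $\langle a\cdot\nabla z,z\rangle=0$ and $|\langle a\cdot\nabla z,Az\rangle|\le\|\nabla a\|_{L^\infty}\langle Az,z\rangle$. Hence $(\log\|z\|)'=-\Lambda+O(1)$, and
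\begin{align*}
\tfrac12\Lambda'\|z\|^2&=-\|(A-\Lambda)z\|^2-\langle a\cdot\nabla z,Az\rangle+\langle Vz,(A-\Lambda)z\rangle\\
&\le(\|\nabla a\|_{L^\infty}\Lambda+C)\|z\|^2.
\end{align*}
So $\Lambda(s')\le q(\Lambda(s)+C)$ whenever $s\le s'\le t$. This shows that $z$ never vanishes, and it proves the lower bound.

Let $X=\int_0^{rt}\Lambda$ and $Y=\int_{rt}^t\Lambda$. Averaging over $s\le rt\le s'$ gives $Y\le qX(1-r)/r+C$, and so $X\ge\alpha(r)(X+Y)-C$. Up to bounded terms, $X=\log(\|z(0)\|/\|z(rt)\|)$ and $X+Y=\log(\|z(0)\|/\|z(t)\|)$. This proves the upper bound.

ii) Repeat the computation for $\mathbf z(s)=(z(s),BN^{-bs/t})\in L^2\oplus\R$, with the operator $A\oplus(bL/t)$ in place of $A$. The transport term acts on the first component only, and $\|\mathsf PVz+g\|\lesssim\|\mathbf z\|$. So the upper bound in i) holds for $\mathbf z$, with a constant independent of $N$ and $B$. Finally $\alpha(r)\ge r/q$.
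\end{proof}

For $w_\theta$, $U$ and $U^*$, the drift $a$ is zero for (RD) and $\pm u_0$ for (NS). By (\ref{gap}), in these cases \emph{we may take $q=1.1$ on subintervals of $[0,\tau]$}. This is the only use of (\ref{gap}).

\subsection{Observability}\label{sobs}

The following Carleman estimate is due to Fursikov and Imanuvilov \cite{FI96}. We include a proof on the torus that covers the parabolic and elliptic cases together.

\begin{lemma}\label{carl}
Let $\omega\subset\Omega$ be open and non-empty, $t_1<t_2$, and $p(t)=\varrho/((t-t_1)(t_2-t))$. There is a smooth function $\varphi<0$ on $\Omega$ with the following property. For $\Phi=p\varphi$, $\iota\in\{0,1/\nu\}$, all large $\varrho$, and all $y\in C^1([t_1,t_2],H^2)$,
$$\iint e^{2\Phi}(p^3|y|^2+p|\nabla y|^2)\le C\iint e^{2\Phi}|\iota\partial_ty-\Delta y|^2+C\iint_\omega e^{2\Phi}p^3|y|^2.$$
The integrals are over $(t_1,t_2)\times\Omega$, the last one over $(t_1,t_2)\times\omega$, and $C$ is independent of $\varrho$.
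\end{lemma}
\begin{proof}
We may take $y$ scalar. Choose a smooth $\psi$ whose critical points all lie in $\omega$, by composing a Morse function with a diffeomorphism. Put $\varphi=e^{\kappa\psi}-2\max e^{\kappa\psi}$, $\sigma=\kappa pe^{\kappa\psi}$ and $v=e^\Phi y$. Then $e^\Phi(\iota\partial_t-\Delta)y=\mathcal Av+\mathcal Sv$, where
$$\mathcal A=\iota\partial_t+2\nabla\Phi\cdot\nabla+\Delta\Phi,\qquad\mathcal S=-\Delta-W,\qquad W=|\nabla\Phi|^2+\iota\partial_t\Phi.$$
Integration by parts gives
\begin{align*}
2\iint\mathcal Av\,\mathcal Sv&=\iint4\nabla^2\Phi(\nabla v,\nabla v)+(\iota\partial_tW+2\nabla\Phi\cdot\nabla W-\Delta^2\Phi)v^2,\\
\iint\sigma|\nabla v|^2&=\iint\sigma v\,\mathcal Sv+(\sigma W+\tfrac12\Delta\sigma)v^2.
\end{align*}
Here $\nabla\Phi=\sigma\nabla\psi$ and $\nabla^2\Phi=\sigma(\kappa\nabla\psi\otimes\nabla\psi+\nabla^2\psi)$. So, with $C_0$ depending only on $\psi$,
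$$4\nabla^2\Phi\ge-C_0\sigma,\qquad2\nabla\Phi\cdot\nabla|\nabla\Phi|^2\ge\sigma^3(4\kappa|\nabla\psi|^4-C_0),\qquad\sigma|\nabla\Phi|^2\le C_0\sigma^3.$$
We have $p\gtrsim\varrho$, $|p'|\lesssim p^2/\varrho$ and $|p''|\lesssim p^3/\varrho^2$. Hence $\sigma^2$ and all other coefficients of $v^2$ above are bounded by $C_\kappa p^3/\varrho$. Combine the first identity with $C_0+1$ times the second, and use $(C_0+1)\sigma|v\,\mathcal Sv|\le|\mathcal Sv|^2+C\sigma^2v^2$. We obtain
$$\iint|\mathcal Av+\mathcal Sv|^2\ge\iint\sigma|\nabla v|^2+\big(\sigma^3(4\kappa|\nabla\psi|^4-C_0')-C_\kappa p^3/\varrho\big)v^2,$$
with $C_0'$ independent of $\kappa$. Fix $\kappa$ so that $4\kappa|\nabla\psi|^4-C_0'\ge1$ outside $\omega$, and then take $\varrho$ large. The claim follows since $e^\Phi|\nabla y|\le|\nabla v|+Cp|v|$.
\end{proof}

\begin{lemma}\label{obs}
Let $z=w_\theta$ or $z=\I h$. For each fixed $t\in(\tau,T]$ we have $\|z(t)\|\lesssim\|z\|_\lambda$.
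\end{lemma}
\begin{proof}
Under Condition \ref{design}b) this follows from (\ref{smooth}). Under a), $\lambda$ dominates a positive multiple of Lebesgue measure on a cylinder $(t_1,t_2)\times\omega$ with $\tau\le t_1<t_2\le t$. By (\ref{smooth}) it suffices to prove, for one fixed $\varrho$, that
\begin{equation}\label{goal}
\iint e^{2\Phi}p^3|z|^2\lesssim\iint_\omega|z|^2.
\end{equation}
For (RD) apply Lemma \ref{carl} to $z$ with $\iota=1/\nu$, and absorb the term $Vz$ by taking $\varrho$ large.

For (NS) the vorticity $\zeta=\operatorname{curl}z$ satisfies
$$|\partial_t\zeta-\nu\Delta\zeta|\lesssim|\nabla\zeta|+|\nabla z|+|z|,\qquad|\Delta z|=|\nabla\zeta|.$$
Take a ball $\omega'\Subset\omega$. Apply Lemma \ref{carl} for $\omega'$ to $\zeta$ with $\iota=1/\nu$, and to $z$ with $\iota=0$, and add. For large $\varrho$ the source terms are absorbed, leaving
$$J:=\iint e^{2\Phi}\big(p^3\zeta^2+p|\nabla\zeta|^2+p^3|z|^2+p|\nabla z|^2\big)\lesssim\iint_{\omega'}e^{2\Phi}p^3(\zeta^2+|z|^2).$$
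Let $0\le\chi\in C_c^\infty(\omega)$ equal one on $\omega'$. Integrating by parts in space,
$$\iint\chi e^{2\Phi}p^3\zeta\operatorname{curl}z\lesssim\iint_\omega e^{2\Phi}(p^3|\nabla\zeta|+p^4|\zeta|)|z|\lesssim J^{1/2}\Big(\iint_\omega e^{2\Phi}p^5|z|^2\Big)^{1/2}.$$
Since $e^{2\Phi}p^5$ is bounded, (\ref{goal}) follows.
\end{proof}

Apply Lemma \ref{obs} at a time in $(\tau,t_{\min})$. Then (\ref{smooth}) and the linearised equation bound all space and time derivatives of $\I h$ on $[t_{\min},T]\times\Omega$ by multiples of $\|\I h\|_\lambda$. This proves Condition \ref{gen}C).

Next fix $0<t_*<\tau<t^*<T$ so close together that $\alpha(t_*/t^*)\ge0.99$, for a value of $q$ valid on all of $[0,T]$. Lemmas \ref{lc} and \ref{obs} give, for $z=w_\theta$ or $z=\I h$,
\begin{equation}\label{holder}
\|z(t_*)\|\lesssim\|z(0)\|^{0.01}\|z\|_\lambda^{0.99}.
\end{equation}
We also have
\begin{equation}\label{logst}
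\|z(0)\|\lesssim L^{-\beta/2}\nH{z(0)}\beta+N^{1/4}\|z(t_*)\|.
\end{equation}
Indeed, if $qt_*\Lambda(0)\le L/4$, this is the lower bound in Lemma \ref{lc}\,i). Otherwise
$$\sqrt L\,\|z(0)\|\lesssim\nH{z(0)}1\le\|z(0)\|^{1-1/\beta}\nH{z(0)}\beta^{1/\beta}.$$
Inserting (\ref{holder}) in (\ref{logst}) and using Young's inequality proves Condition \ref{gen}D).

\subsection{Approximate inversion of the linearised flow}

From now on $s\in[0,t_*]$ and $r=s/t_*$. Over a time step of length $1/L$, the quantity $N^r$ changes by a bounded factor.

Let $S=U(t_*,0)$, acting on $L^2$. For $0<c\le1$, let $\pi_c$ be the spectral projector of $SS^*$ for $[N^{-2c},\infty)$, and define
$$S_c^{-1}=S^*(SS^*)^{-1}\pi_c,\qquad R_s^c=S_c^{-1}U(t_*,s),\qquad E=\operatorname{range}S_1^{-1}.$$
Then $\|S_c^{-1}\|\le N^c$, $SS_c^{-1}=\pi_c$, and $S_c^{-1}S$ is an orthogonal projector. Every $S_c^{-1}$ takes values in $E$. The operator $R^c_s$ converts a source at time $s$ into an initial condition with nearly the same effect at time $t_*$.

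\begin{lemma}\label{inv}
We have $\dim E\lesssim L^{d/2}$, and
\begin{gather}
\|R_s^c\|\lesssim N^{1.1cr},\qquad\|(1-\pi_c)U(t_*,s)\|\lesssim N^{-c(1-r)/1.1},\label{R}\\
\nH hj\lesssim L^{j/2}\|h\|\qquad\text{for }h\in E\text{ and each fixed }j\ge0.\label{bern}
\end{gather}
\end{lemma}
\begin{proof}
Lemma \ref{lc}\,i) for the adjoint equation reads
$$\|U(t_*,s)^*y\|\lesssim\|y\|^{1-\alpha}\|S^*y\|^\alpha,\qquad\alpha=\alpha(1-r)\ge\frac{1-r}{1.1},\quad1-\alpha\le1.1r.$$
If $y=(S_c^{-1})^*h$, then $\|y\|\le N^c\|h\|$ and $\|S^*y\|\le\|h\|$. This gives the first bound in (\ref{R}). If $\pi_cy=0$, then $\|S^*y\|\le N^{-c}\|y\|$. This gives the second.

Every $h\in E$ has the form $S^*y$ with $\|y\|\le N\|h\|$. The same inequality shows that $y_1=U(t_*,1/L)^*y$ satisfies $\|y_1\|\lesssim\|h\|$. As $h=U(1/L,0)^*y_1$, (\ref{bern}) follows from (\ref{smooth}). By (\ref{bern}) with $j=1$ and the min-max principle, $\dim E$ is at most the number of eigenvalues of $1-\Delta$ below $CL$.
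\end{proof}

\subsection{The normal form}\label{snf}

We now prove Condition \ref{gen}E). Let $Q(w)=\mathscr N(u_0+w)-\mathscr N(u_0)-D\mathscr N(u_0)w$, suppressing the time variable. Then
\begin{equation}\label{duh}
w_\theta(t)=U(t,0)(\theta-\theta_0)+\int_0^tU(t,s)Q(w_\theta(s))\,ds.
\end{equation}
For (NS), $Q(w)=-\mathsf P(w\cdot\nabla w)$. For (RD), $Q$ is the second order Taylor remainder of $f$. Since $H^k\subset C^1$ and $H^{k-1}$ is an algebra, in both cases
\begin{equation}\label{Q}
\nH{Q(w)}{k-1}\lesssim\nH wk^2,\qquad\|Q(w)-Q(w')\|\lesssim(\nH wk+\nH{w'}k)\nH{w-w'}1
\end{equation}
on bounded subsets of $H^k$. We first construct $K$ on the set
$$\G=\{\theta:\nH{\theta-\theta_0}\beta\le M+1,\ \|w_\theta(t_*)\|\le N^{-0.49}\}.$$

The natural candidate is $\int_0^{t_*}R_s^cQ(w_\theta(s))ds$. But an error below $N^{-1/2}$ needs $c>1/2$, whereas our estimates give this map a small Lipschitz constant only if $c$ is well below $1/2$. We therefore split the source in two and use a different cut-off for each part.

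\medskip\noindent\textbf{Step 1: Splitting the solution.} For $\theta\in\G$ put
$$w^\flat_\theta(s)=U(s,0)S_{0.3}^{-1}w_\theta(t_*),\qquad w^\sharp_\theta=w_\theta-w^\flat_\theta,\qquad\eta=L^{(k-\beta)/2}.$$
We claim that
\begin{equation}\label{decay}
\nH{w_\theta(s)}k+\nH{w_\theta^\sharp(s)}k\lesssim\eta N^{-0.43r},\qquad\nH{w^\flat_\theta(s)}k\lesssim\eta N^{-0.18-0.27r}.
\end{equation}
By (\ref{logst}), $\|w_\theta(0)\|\lesssim L^{-\beta/2}$. Moreover
$$\|w^\flat_\theta(t_*)\|\le\|w_\theta(t_*)\|\le L^{-\beta/2}N^{-0.48},\qquad\|w_\theta^\flat(0)\|\le L^{-\beta/2}N^{-0.18}.$$
Lemma \ref{lc}\,ii), with $g=0$ and with $b=0.48$ and $b=0.3$ respectively, gives
$$\|w_\theta(s)\|\lesssim L^{-\beta/2}N^{-0.43r},\qquad\|w^\flat_\theta(s)\|\lesssim L^{-\beta/2}N^{-0.18-0.27r}.$$
Passing to the $H^k$-norm costs a factor $L^{k/2}$. For $s\ge1/L$ this follows from (\ref{smooth}) over a step of length $1/L$. For $s\le1/L$ it suffices to check it at $s=0$, where it follows from interpolation for $w_\theta$ and from (\ref{bern}) for $w^\flat_\theta$. The bound for $w^\sharp_\theta$ follows since $0.18+0.27r\ge0.43r$.

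\medskip\noindent\textbf{Step 2: Definition and size of $K$.} For $\theta\in\G$ let
$$K(\theta)=\int_0^{t_*}\Big\{R_s^{0.6}\,Q(w^\sharp_\theta)+R_s^{0.38}\big[Q(w_\theta)-Q(w_\theta^\sharp)\big]\Big\}ds\ \in E.$$
For the three cut-offs we use, (\ref{R}) gives the following bounds, up to constants.
$$\begin{array}{c|ccc}
c&0.3&0.38&0.6\\\hline
\|R_s^c\|&N^{0.33r}&N^{0.42r}&N^{0.66r}\\
\|(1-\pi_c)U(t_*,s)\|&N^{-0.27(1-r)}&N^{-0.34(1-r)}&N^{-0.54(1-r)}
\end{array}$$
By (\ref{Q}) and (\ref{decay}),
$$\|K(\theta)\|\lesssim\eta^2\int_0^{t_*}N^{(0.66-0.86)r}ds\lesssim\eta^2/L.$$
So (\ref{bern}) and (\ref{kb}) give
\begin{equation}\label{size}
\nH{K(\theta)}\gamma\lesssim L^{\gamma/2+k-\beta-1}=o(L^{-1-d/2})=o(\rho^{-2}).
\end{equation}

\medskip\noindent\textbf{Step 3: The linearisation error.} Let $e=w_\theta(t_*)-S(\Psi\theta-\theta_0)$. By (\ref{duh}) and $SS_c^{-1}=\pi_c$,
$$e=\int_0^{t_*}\Big\{(1-\pi_{0.6})U(t_*,s)Q(w_\theta^\sharp)+(1-\pi_{0.38})U(t_*,s)\big[Q(w_\theta)-Q(w_\theta^\sharp)\big]\Big\}ds.$$
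By (\ref{Q}) and (\ref{decay}), $\|Q(w_\theta^\sharp)\|\lesssim N^{-0.86r}$ and $\|Q(w_\theta)-Q(w_\theta^\sharp)\|\lesssim N^{-0.18-0.7r}$. Therefore
\begin{equation}\label{err}
\|e\|\lesssim\sup_{0\le r\le1}\big(N^{-0.54(1-r)-0.86r}+N^{-0.34(1-r)-0.18-0.7r}\big)\lesssim N^{-0.52}.
\end{equation}
For $t\in[\tau,T]$ we have
$$w_\theta(t)-U(t,0)(\Psi\theta-\theta_0)=U(t,t_*)e+\int_{t_*}^tU(t,t')Q(w_\theta(t'))\,dt'.$$
By (\ref{smooth}), (\ref{Q}) and (\ref{decay}), the integrand is $O(N^{-0.86})$ in $H^{k-1}\subset L^\infty$. Using (\ref{smooth}) over the fixed interval $[t_*,\tau]$, we conclude that
\begin{equation}\label{concl}
\|w_\theta\|_\infty\lesssim N^{-0.49},\qquad\|w_\theta-\I(\Psi\theta-\theta_0)\|_\infty\lesssim N^{-0.52}\qquad\text{for }\theta\in\G.
\end{equation}

\medskip\noindent\textbf{Step 4: The Lipschitz bound.} Let $\theta,\theta'\in\G$ be distinct, and put
$$B=\nH{\theta-\theta'}1,\qquad z=w_\theta-w_{\theta'},\qquad z^\sharp=w^\sharp_\theta-w^\sharp_{\theta'},\qquad g=Q(w_\theta)-Q(w_{\theta'}).$$
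By (\ref{smooth}), $\nH{z(s)}1\lesssim B$. Hence $\|g(s)\|\lesssim\eta BN^{-0.43r}$.

The purpose of the splitting is that $z^\sharp$ decays in time relative to $B$, although $z$ need not. Both functions solve the linearised equation with source $g$. By (\ref{duh}),
\begin{align*}
z^\sharp(0)&=(1-S_{0.3}^{-1}S)z(0)-\int_0^{t_*}R_s^{0.3}g(s)\,ds,\\
z^\sharp(t_*)&=(1-\pi_{0.3})Sz(0)+\int_0^{t_*}(1-\pi_{0.3})U(t_*,s)g(s)\,ds.
\end{align*}
The table gives $\|z^\sharp(0)\|\lesssim B$ and $\|z^\sharp(t_*)\|\lesssim BN^{-0.27}$. Lemma \ref{lc}\,ii) with $b=0.27$ then yields $\|z^\sharp(s)\|\lesssim BN^{-0.24r}$.

Since $z^\sharp(0)-z(0)\in E$, (\ref{bern}) gives $\nH{z^\sharp(0)}1\lesssim\sqrt LB$. Duhamel's formula on $[\max(0,s-1/L),s]$ and (\ref{smooth}) now give
$$\nH{z^\sharp(s)}1\lesssim\sqrt L\,BN^{-0.24r}.$$
Finally,
$$K(\theta)-K(\theta')=\int_0^{t_*}\Big\{(R_s^{0.6}-R_s^{0.38})\big[Q(w_\theta^\sharp)-Q(w_{\theta'}^\sharp)\big]+R_s^{0.38}g\Big\}ds.$$
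By (\ref{Q}), (\ref{decay}) and the table, its $L^2$-norm is at most a constant times
$$\eta B\int_0^{t_*}\big(\sqrt L\,N^{(0.66-0.43-0.24)r}+N^{(0.42-0.43)r}\big)ds\lesssim\eta B/\sqrt L.$$
By (\ref{bern}), the Lipschitz constant of $K$ in $H^1$ is $O(\eta)$. This is $o(L^{-d/2})$, because $\beta-k>d$.

\medskip\noindent\textbf{Step 5: Extension and conclusion.} By Kirszbraun's theorem, a Lipschitz map from a subset of a Hilbert space into a Hilbert space extends to the whole space with the same constant. Extend $K$ in this way to a map $H^1\to(E,\nH\cdot1)$. Then compose it with the nearest point projection onto the closed convex hull of $K(\G)$. The resulting map agrees with $K$ on $\G$, has the same Lipschitz bound, and satisfies (\ref{size}) everywhere.

By (\ref{concl}), it remains to show that every $\theta$ considered in Condition \ref{gen}E) lies in $\G$. So let $\nH{\theta-\theta_0}\beta\le M$, and note that $\delta^{0.99}=o(N^{-0.49})$. If $\|w_\theta\|_\lambda\le2\delta$, then $\theta\in\G$ by (\ref{holder}).

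Suppose instead that $h=\Psi\theta-\theta_0$ satisfies $\|\I h\|_\lambda\le2\delta$. Then $\|Sh\|=o(N^{-0.49})$ by (\ref{holder}). Since $K(\theta_0)=0$, the path
$$\vartheta_x=\Psi^{-1}(\theta_0+xh),\qquad0\le x\le1,$$
runs continuously in $H^1$ from $\theta_0$ to $\theta$. As $\vartheta_x-\theta_0=xh-K(\vartheta_x)$, it stays in the $H^\beta$-ball of radius $M+1$ about $\theta_0$. Whenever $\vartheta_x\in\G$, (\ref{err}) gives
$$\|w_{\vartheta_x}(t_*)\|\le\|Sh\|+O(N^{-0.52})\le\tfrac12N^{-0.49}.$$
So the continuous function $x\mapsto\|w_{\vartheta_x}(t_*)\|$ starts at zero and takes no value in $(\frac12N^{-0.49},N^{-0.49}]$. Hence $\theta=\vartheta_1\in\G$. This proves Condition \ref{gen}E) and completes the proof of Theorem \ref{main}. \qed

\end{document}
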